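\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sR}{{}^*\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\na}{\nabla}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\norm}[1]{\Vert#1\Vert}
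\newcommand{\tn}[1]{\vert\!\vert\!\vert#1\vert\!\vert\!\vert}
\newcommand{\Es}{E_{\mathrm{sph}}}
\newcommand{\Em}{E_{\mathrm{mod}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\oo}{\mathfrak o}

\title{Convergence of Teichm\"uller harmonic map flow through degenerating collars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Teichm\"uller harmonic map flow from a closed surface of genus at least two into a closed real-analytic manifold has finite length, and converges as $t\to\infty$ to a unique collection of branched minimal immersions and constant maps, unless the energy of a bubble escapes into the thin part of the domain. For targets of nonpositive curvature this gives convergence for all initial data. The domain is allowed to degenerate, and neither subsequences nor diffeomorphisms are needed. The proof rests on a gradient inequality for the Dirichlet energy, as a function of both map and metric, which is uniform over all hyperbolic metrics.
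\end{abstract}

\maketitle

\section{Introduction and results}

Let $M$ be a closed oriented surface of genus at least two and let $(N,g_N)$ be a closed Riemannian manifold. The Teichm\"uller harmonic map flow of Rupflin and Topping \cite{RT1} evolves a map $u:M\to N$ together with a hyperbolic metric $g$ on $M$ by
\begin{equation}\label{eq:flow}
\partial_tu=\tau_g(u),\qquad \partial_tg=\tfrac{\eta^2}4\Rea P_g\Phi(u,g).
\end{equation}
Here $\eta>0$ is a constant, $\tau_g$ is the tension field, $\Phi$ is the Hopf differential, and $P_g$ is the $L^2$-orthogonal projection onto holomorphic quadratic differentials. This is a gradient flow of $E(u,g)=\frac12\int_M|du|_g^2\,dv_g$, and its purpose is to turn an arbitrary map into minimal surfaces. When no minimal surface of the topological type of $M$ is within reach, the flow changes the topology by pinching closed geodesics.

The results of \cite{RT1,RTZ,HRT} show that along a suitable sequence of times $t_i\to\infty$, and after pull-back by diffeomorphisms, a global solution converges to a collection of branched minimal immersions and constant maps. For cylinders with a Plateau boundary condition the corresponding theory is due to Rupflin \cite{R1} and Rupflin and Schrecker \cite{RS}, and a related flow with free boundary was introduced in \cite{RSW}.

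Convergence along a sequence leaves open whether the flow selects a definite minimal surface at all. Kohout, Rupflin and Topping \cite{KRT} showed that for smooth targets it need not, at least for flows from the torus. For real-analytic targets they proved convergence provided that the metric does not degenerate and no bubbles form. Their proof uses a \L ojasiewicz--Simon inequality \cite{Si} near a fixed smooth critical point, so it does not apply when the topology changes.

Here we prove convergence through such a change of topology. For targets of nonpositive curvature, every smooth initial pair gives a smooth solution for all time \cite{RT3}, and we obtain the following.

\begin{thm}\label{thm:1}
Let $(N,g_N)$ be closed, real-analytic and of nonpositive sectional curvature. For every smooth initial map and every initial hyperbolic metric, the solution of \eqref{eq:flow} has finite length and converges as $t\to\infty$ to a unique limit made of branched minimal immersions and constant maps, as described in Theorem \ref{thm:2}\,\textup{(b)} with $S=\emptyset$.
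\end{thm}

To state the general result, let $\Es\in(0,\infty]$ be the infimum of the energies of nonconstant harmonic maps $S^2\to N$. Thus $\Es=\infty$ in Theorem \ref{thm:1}. We write $E_r(u,g)$ for the energy of $u$ on the thin part $\{\inj_g<r\}$.

\begin{thm}\label{thm:2}
Let $(N,g_N)$ be closed and real-analytic, and let $(u,g)$ be a smooth solution of \eqref{eq:flow} on $[0,\infty)$. Then at least one of the following holds.
\begin{itemize}
\item[(a)] $\liminf_{t\to\infty}E_r(u(t),g(t))\ge\Es$ for every $r>0$.
\item[(b)] The solution has finite length,
\[
\int_0^\infty\norm{\partial_tu}_{L^2(M,g)}+\norm{\partial_tg}_{L^2(M,g)}\,dt<\infty .
\]
There are a nonempty open set $\Omega\subset M$, a complete hyperbolic metric $g_\infty$ of finite area on $\Omega$, a finite set $S\subset\Omega$ and a map $u_\infty:\Omega\to N$ such that, as $t\to\infty$,
\[
g(t)\to g_\infty\text{ in }C^\infty_{loc}(\Omega),\qquad u(t)\to u_\infty\text{ in }H^1_{loc}(\Omega\setminus S),
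\]
and $\inj_{g(t)}\to0$ on $M\setminus\Omega$. On each component of $\Omega$, the map $u_\infty$ extends across the punctures to a branched minimal immersion or a constant map. If $\Es=\infty$ then $S=\emptyset$.
\end{itemize}
\end{thm}

In particular the flow converges if $N$ contains no harmonic spheres, and it converges for every analytic target if the injectivity radius does not tend to zero. In general, collars may degenerate and bubble trees may form in the thick part at the same time.

Theorem \ref{thm:2} follows from an estimate for arbitrary maps and metrics. We call a nondecreasing function $\varphi:[0,\infty)\to[0,\infty)$ \emph{admissible} if it vanishes exactly at $0$ and $\int_0^1d\eps/\varphi(\eps)<\infty$. The minimum of finitely many admissible functions is admissible.

\begin{thm}\label{thm:3}
Let $(N,g_N)$ be closed and real-analytic and let $E_0<\infty$.
\begin{itemize}
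\item[(i)] There are a finite set $\Xi\subset\R$ and an admissible $\varphi$ such that
\[
\varphi\big(\dist(E(u,g),\Xi)\big)\le\norm{\inj_g^{-1/2}\tau_g(u)}_{L^2(M,g)}+\norm{P_g\Phi(u,g)}_{L^2(M,g)}
\]
for every hyperbolic metric $g$ and every $u\in H^2(M,N)$ with $E(u,g)\le E_0$.
\item[(ii)] Given also $r>0$ and $E_1<\Es$, we can choose $\Xi$ and $\varphi$ so that
\[
\varphi\big(\dist(E(u,g),\Xi)\big)\le\norm{\tau_g(u)}_{L^2(M,g)}+\norm{P_g\Phi(u,g)}_{L^2(M,g)}
\]
for all such pairs that satisfy $E_r(u,g)\le E_1$.
\end{itemize}
\end{thm}

The hypothesis on the thin part cannot be dropped from (ii), even for $N=S^2$; see Appendix \ref{app}. We do not know whether the limit is unique in case (a) of Theorem \ref{thm:2}, and we do not treat surfaces with boundary.

For a fixed domain, gradient inequalities in the presence of bubbles were obtained for special targets or special bubble trees in \cite{To,R2,Wa}, among others; see also \cite{RWW}. A degenerating domain brings a further difficulty. The ends of a collar need not be mapped to nearby points, and the curve between them may be very long and far from geodesic. It pulls on the rest of the surface with a force that can be much larger than the norm $\de$ of the gradient.

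We separate necks according to their conformal length. If the length exceeds $16|\log\de|$, we cut out the middle of the neck and replace it by a linear spring. This changes the gradient by $O(\de)$ and the energy by $O(\de^{4/3})$, whatever the shape of the curve. The starting point is the control of the mean velocity along a cylinder by the horizontal part of the Hopf differential, as in \cite[Lemmas 2.8, 4.1 and 4.2]{RS}. The shorter necks interact with the rest of the surface through series in $\la$ and $e^{-\la}$, where $\la$ is the length. We do not claim that these series converge, but we prove Gevrey bounds for them, and show that functions with such expansions cannot oscillate.

Series of this kind are familiar from Dulac's problem on limit cycles. The use of a Phragm\'en--Lindel\"of argument for them goes back to Ilyashenko \cite{Il}, and finiteness theorems in that setting are proved in \cite{KRS,OAI}. We give a self-contained proof of the statement we need. It uses elimination by Weierstrass division in the manner of \L ojasiewicz and of \cite{DD}, and an induction over exponential scales in the spirit of \cite{LR}. Inequalities with an admissible $\varphi$ in place of a power were introduced by Kurdyka \cite{Ku}, and we derive ours by the polar curve argument of \cite{DK}.

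The paper is organised as follows. Section \ref{sec:main} deduces the theorems from three auxiliary results. These are the replacement of long necks by springs, proved in Section \ref{sec:cut}, the expansion of harmonic necks, proved in Section \ref{sec:exp}, and the finiteness theorem, proved in Section \ref{sec:fin}.

\section{Proof of the main results}\label{sec:main}

We first fix notation and state the auxiliary results. We write $A\lesssim B$ for $A\le CB$. When we work with a sequence, $C$ is independent of the index, and the index is often omitted.

Embed $N$ analytically in $\R^n$ and let $\pi_N$ be the nearest point projection on a small tubular neighbourhood $O$. We equip $O$ with the analytic metric $G=\pi_N^*g_N+|d(\mathrm{id}-\pi_N)|^2$. The reflection $2\pi_N-\mathrm{id}$ is an isometry, so $N$ is totally geodesic. Energy, tension and Hopf differential are therefore unchanged if we regard a map into $N$ as a map into $(O,G)$. On a flat cylinder $Z_\la=[0,\la]\times S^1$, with $S^1=\R/2\pi\Z$, the tension is
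\[
f=\Delta u-Q(u),\qquad Q(u)=-\Gamma(u)(u_s,u_s)-\Gamma(u)(u_\theta,u_\theta),
\]
where $\Gamma$ denotes the Christoffel symbols of $G$. A bar denotes the mean over $\theta$. We set $u^\perp=u-\bar u$ and
\[
w(s)=1+\min(s,\la-s),\qquad \Pi(s)=\frac1{2\pi}\int_{\{s\}\times S^1}|u_s|_G^2-|u_\theta|_G^2\,d\theta .
\]
Then $\Pi'=2\,\overline{G(f,u_s)}$, so $\Pi$ is constant if $u$ is harmonic.

A \emph{model} consists of a compact, possibly disconnected surface $\Sigma$ with the following structure. It carries smooth metrics $g_\si$ that depend analytically on a parameter $\si$ in a ball of some $\R^d$. Each boundary circle has a fixed collar of length $2$ on which $g_\si=ds^2+d\theta^2$. The boundary circles are divided into pairs, each of which is a \emph{neck pair} or a \emph{spring pair}. Given lengths $\la=(\la_j)$, we form $\Sigma(\la)$ by gluing $[1,\la_j-1]\times S^1$ between the circles of the $j$th neck pair. Together with the two collars, this forms a flat cylinder $[-1,\la_j+1]\times S^1$. If $v:\Sigma(\la)\to O$ takes constant values $b_k^\pm$ on the circles of the $k$th spring pair, and $\mu=(\mu_k)$ are real numbers, we set
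\[
\Em(v,\si,\mu,\la)=E(v,g_\si)+\pi\sum_k\mu_k^2\,|b_k^+-b_k^-|^2_{G(b_k^-)} .
\]

An \emph{almost minimal sequence} is a sequence of pairs $(u_i,g_i)$ as in part (i), or as in part (ii), of Theorem \ref{thm:3}, together with numbers $0<\de_i\to0$ that bound the right-hand side of the corresponding inequality.

\begin{lemma}\label{lem:cut}
There is a countable list of models with the following property. Let $\eps>0$ and an almost minimal sequence be given. After passing to a subsequence, there are a model in the list, parameters $\si_i\to\si_\infty$, $\mu_i\to0$ and $\la_{i,j}\to\infty$, and maps $v_i\in H^2(\Sigma(\la_i),O)$ that are constant on each spring circle, such that:
\begin{itemize}
\item[(a)] $v_i|_\Sigma$ converges in $H^2$ to a smooth map, and $\norm{\tau(v_i)}_{L^2(\Sigma)}+\norm{\Phi(v_i)}_{L^1(\Sigma)}\lesssim\de_i$.
\item[(b)] On each cylinder $[-1,\la+1]\times S^1$ the map $v=v_i$ is harmonic, with $|\Pi|\lesssim\de\la^{-3/2}$ and $\bar v'(\la/2)=o(e^{-\la/40})$. On $Z_\la$,
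\begin{equation}\label{eq:small}
\dist(v,N)\le\eps,\qquad |\na v|+|\na^2v|+|\na^3v|\le\eps e^{-w/20}.
\end{equation}
\item[(c)] For each spring pair, $\mu|b^+-b^-|^2\lesssim\de$. The mean of the outward normal derivative of $v$ over the circle carrying $b^\mp$ is $\pm\mu^2(b^+-b^-)+O(\de)$.
\item[(d)] $|E(u_i,g_i)-\Em(v_i,\si_i,\mu_i,\la_i)|\lesssim\de_i^{4/3}$.
\end{itemize}
\end{lemma}

The remaining necks are described by functions of the following kind.

\begin{defn}
Let $\cH$ be the complexification of a real Banach space. A holomorphic map $h$ from a sector $\{|\arg\la|<\eps,\ |\la|>1/\eps\}$ to $\cH$, real for real $\la$, is a \emph{Dulac function} if there are $\cH$-valued polynomials $P_k$ and a constant $C$ such that
\begin{equation}\label{eq:dulac}
\Big\Vert h(\la)-\sum_{k=1}^{K-1}P_k(\la)e^{-k\la}\Big\Vert\le(K|\la|)^{CK}e^{-K\Rea\la}\qquad\text{for all }K\ge1 .
\end{equation}
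\end{defn}

By Cauchy's estimate, $h'$ is again a Dulac function. Both $h$ and $h'$ decay exponentially.

Let $A^p$ be the space of $\C^n$-valued functions on $S^1$ with $\sum_k(1+|k|)^p|\hat\psi_k|<\infty$. The \emph{data} $\xi=(m,c,\psi_-,\psi_+)$ of a map $U$ on $Z_\la$ are
\begin{equation}\label{eq:data}
m=\bar U(\tfrac\la2),\qquad c=e^{\la/40}\bar U'(\tfrac\la2),\qquad \psi_\mp=\tfrac12\big(U^\perp\mp|\partial_\theta|^{-1}U_s^\perp\big),
\end{equation}
where $\psi_-$ is evaluated at $s=0$ and $\psi_+$ at $s=\la$. Let $\cD$ be the set of complex data for which $\dist(m,N)$, $|c|$ and $\norm{\psi_\pm}_{A^{3/2}}$ are less than $\eps_0$. Let $\cH$ be the Banach space of bounded holomorphic maps $\cD\to(A^{3/2}\times A^{1/2})^2$.

\begin{lemma}\label{lem:exp}
If $\eps_0$ is small, then for real $\xi\in\cD$ and large $\la$ there is a harmonic map $U_{\xi,\la}:Z_\la\to O$ with data $\xi$. It depends analytically on $(\xi,\la)$ and is constant if $c=0$ and $\psi_\pm=0$. Every harmonic map satisfying \eqref{eq:small} with sufficiently small $\eps$ is of this form. The Cauchy data $(U,U_s)$ of $U_{\xi,\la}$ at $s=1$ and $s=\la-1$ are given by
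\[
H_0(\xi)+h(\la/40)(\xi),
\]
where $H_0\in\cH$ and $h$ is an $\cH$-valued Dulac function.
\end{lemma}

\begin{thm}\label{thm:fin}
On a box $B=\{(a,\la)\in\R^d\times\R^m:|a_i|<r,\ \la_j>1/r\}$ consider a function
\[
\cE(a,\la)=F(a,h_1(\la_1),\dots,h_m(\la_m)).
\]
Here the $h_j$ are Dulac functions defined near $[1/r,\infty)$, and $F$ is real-analytic near the closure of the set of its arguments. Then every subset of $B$ defined by finitely many polynomial equations and inequalities in $a$, $\la$, $\cE$ and the partial derivatives of $\cE$ has finitely many connected components.
\end{thm}

\begin{cor}\label{cor:KL}
For such a function $\cE$ there is an admissible $\varphi$ such that, for small $a$ and large $\la_j$,
\[
\varphi(|\cE-F(0)|)\le|\partial_a\cE|+\sum_j\la_j^{3/2}|\partial_{\la_j}\cE| .
\]
\end{cor}

\subsection{Proof of Theorem \ref{thm:3}}

\emph{Step 1: an analytic functional.} Fix a model. Let $\chi$ be a smooth function on $\Sigma$ that equals $1$ near the circles $s=0$ and $s=\la_j$ of the necks and is supported within distance $\frac12$ of them. Consider the Hilbert spaces
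\begin{align*}
X&=\{v\in H^2(\Sigma,\R^n):\chi v\in H^3,\ v\text{ is constant on each spring circle}\},\\
Y&=\{f\in L^2(\Sigma,\R^n):\chi f\in H^1\}.
\end{align*}
Our unknown is $y=(v,(m_j,c_j)_j,\si,\mu)$ with $v\in X$. It determines data $\xi_j=(m_j,c_j,\psi_-,\psi_+)$ for each neck, where $\psi_\pm$ are computed from $v$ by \eqref{eq:data}. The map $y\mapsto\xi_j$ is linear and compact, since $H^{5/2}(S^1)$ embeds compactly in $A^{3/2}$.

Given small $H=(H_j)$ with $H_j\in\cH$, we write $(U,U_s)$ for the Cauchy data $H_0(\xi_j)+H_j(\xi_j)$ on the circles of the neck pairs, and set
\[
\cM(y,H)=\big(\tau_{g_\si}(v),\ v-U\big)\in Y\times H^{3/2}.
\]
Let $\hat v$ be obtained by adding to $v$ a fixed linear $H^2$-extension of $U-v$, supported in the collars of these circles. If $H=H(\la):=(h(\la_j/40))_j$, then $\hat v$ and the maps $U_{\xi_j,\la_j}$ fit together to a continuous map on $\Sigma(\la)$. Let $\cF(y,H)$ be the value of $\Em$ on this map. If $U^t$ is the harmonic map with data $(m,tc,t\psi_\pm)$, the first variation formula shows that the energy of $U^1$ on $[1,\la-1]\times S^1$ is
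\[
\int_0^1\Big[\int_{S^1}G(U^t)(U^t_s,\partial_tU^t)\,d\theta\Big]_{s=1}^{s=\la-1}dt .
\]
This involves only Cauchy data, and we use it to define $\cF(y,H)$ for all small $H$.

\emph{Step 2: a local inequality.} Call $y_*$ a \emph{limit point} if its $v$-component is smooth with values in $O$, its data lie in $\cD$, and $\cM(y_*,0)=0$. Both $\cM$ and $\cF$ are analytic near $(y_*,0)$. The operator $\partial_y\cM(y_*,0)$ is a compact perturbation of the map that sends $y$ to $\Delta v$ and the traces of $v$ on the neck pairs. By elliptic regularity it has closed range and finite-dimensional kernel.

Let $p$ be the orthogonal projection onto this kernel, and choose a bounded operator $B$ with $B\,\partial_y\cM(y_*,0)=\mathrm{id}-p$. We apply the inverse function theorem to $y\mapsto p(y-y_*)+B\cM(y,H)$. It gives an analytic family $y(a,H)$, parametrised by $a$ in the kernel, such that
\[
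\norm{y-y(a,H)}\lesssim\norm{\cM(y,H)}\qquad\text{for }a=p(y-y_*)
\]
and all $(y,H)$ near $(y_*,0)$. Put $\cE(a,\la)=\cF(y(a,H(\la)),H(\la))$ and
\[
D(y,\la)=\norm{\cM}+\norm{\partial_y\cF}+\sum_j\la_j^{3/2}|\partial_{\la_j}\cF|,
\]
where $\cM$ and $\cF$ are evaluated at $(y,H(\la))$. For $a$ as above we have
\[
|\cE-\cF|\lesssim D^2,\qquad|\partial_a\cE|\lesssim D,\qquad|\partial_{\la_j}\cE-\partial_{\la_j}\cF|\lesssim D\,\norm{h'(\la_j/40)} .
\]
The last factor decays exponentially. Corollary \ref{cor:KL} therefore gives $\varphi_0(|\cE-E_*|)\lesssim D$, where $E_*=\cF(y_*,0)$ and $\varphi_0$ is admissible. Either $|\cE-E_*|\ge\frac12|\cF-E_*|$ or $|\cF-E_*|\lesssim D^2$. With $\varphi(\eps)=c\min(\varphi_0(\eps/2),\eps^{1/2})$ we obtain
\begin{equation}\label{eq:local}
\varphi(|\cF(y,H(\la))-E_*|)\le D(y,\la)
\end{equation}
for $y$ in a neighbourhood of $y_*$ and all large $\la_j$.

There are countably many models, and each space $X$ is separable. Hence countably many of these neighbourhoods cover all limit points. Let $(E^{(k)},\varphi^{(k)})$, $k\ge1$, be the corresponding values and functions.

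\emph{Step 3: almost minimal sequences.} Apply Lemma \ref{lem:cut} with a small $\eps$. Let $y_i$ consist of $v_i|_\Sigma$, the data $(m_j,c_j)$ of $v_i$, and $\si_i,\mu_i$. Since $v_i$ is harmonic near the support of $\chi$, a subsequence of $y_i$ converges. By Lemma \ref{lem:exp}, the glued map of Step 1 is $v_i$ itself. Thus $\cM=(\tau(v_i),0)$ has norm $O(\de_i)$, and the limit of $y_i$ is a limit point.

We compute $\partial_y\cF$ by the first variation formula. The necks and the gluing circles contribute nothing, since $v_i$ is harmonic there. The interior of $\Sigma$ and the variation of $\si$ contribute $O(\de)$ by (a). If $b^\pm$ are varied in bounded directions $\dot b^\pm$, the spring contributes
\[
2\pi\mu^2G(b^-)(b^+-b^-,\dot b^+-\dot b^-)+O(\mu^2|b^+-b^-|^2).
\]
By (c) this cancels the two boundary terms up to $O(\de)$, and also $|\partial_\mu\cF|\lesssim\de$. Finally $\partial_{\la_j}\cF=-\pi\Pi$, with $\Pi$ computed on the $j$th neck. So (b) gives $D(y_i,\la_i)\lesssim\de_i$. Combining \eqref{eq:local} with (d), we find $k$ such that, along the subsequence,
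\begin{equation}\label{eq:seq}
\min\big(\varphi^{(k)}(e_i/2),e_i^{3/4}\big)\lesssim\de_i,\qquad e_i=|E(u_i,g_i)-E^{(k)}| .
\end{equation}

\emph{Step 4: uniformity.} Suppose that (i) or (ii) is false. Then for every $i$ it fails for
\[
\Xi_i=\{E^{(1)},\dots,E^{(i)}\},\qquad\varphi_i(\eps)=\tfrac1i\min\big(1,\eps^{3/4},\varphi^{(1)}(\eps/2),\dots,\varphi^{(i)}(\eps/2)\big).
\]
We obtain an almost minimal sequence with $\de_i<\varphi_i(\dist(E(u_i,g_i),\Xi_i))$. This contradicts \eqref{eq:seq}. \qed

\subsection{Convergence of the flow}

We use the following results of \cite{RT4} on curves $g(t)$ of hyperbolic metrics whose velocity is the real part of a holomorphic quadratic differential. First, $\inj_{g(t)}(x)^{1/2}$ is Lipschitz with respect to $L^2$-arclength, uniformly in $x$, and $|\partial_tg|_g\le C_r\norm{\partial_tg}_{L^2}$ on $\{\inj_g\ge r\}$. Second, if the curve has finite length, then it converges locally smoothly on a nonempty open set $\Omega$ to a complete hyperbolic metric of finite area, and $\inj_{g(t)}\to0$ outside $\Omega$.

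\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:2}]
Let $\de(t)=\norm{\tau_g(u)}_{L^2}+\norm{P_g\Phi}_{L^2}$. This is comparable to the speed of the flow, and $-\frac{d}{dt}E$ is comparable to $\de^2$. Let $E_\infty=\lim_{t\to\infty}E(t)$. For a Lipschitz function $\zeta$ put $E^\zeta=\frac12\int\zeta|du|^2dv_g$. As long as $\zeta$ is supported in a fixed thick part and has bounded gradient, \eqref{eq:flow} gives
\begin{equation}\label{eq:locen}
\big|\tfrac d{dt}E^\zeta\big|\lesssim\de+\de^2 .
\end{equation}

Suppose that (a) fails. Then there are $r>0$, numbers $E_1<E_2<\Es$ and times $t_i\to\infty$ at which $E_r\le E_1$. Let $\varphi$ and $\Xi$ be given by Theorem \ref{thm:3}\,(ii) for $r/4$ and $E_2$. Choose a Lipschitz function $\zeta$ of $\inj_{g(t_i)}$, with values in $[0,1]$, that vanishes where $\inj_{g(t_i)}\le r/2$ and equals $1$ where $\inj_{g(t_i)}\ge r$. There is $c>0$ such that, while $\int_{t_i}^t\de<c$, the support of $\zeta$ stays in $\{\inj_{g(t)}>r/4\}$ and \eqref{eq:locen} holds.

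Let $[t_i,T)$ be the maximal interval on which $\int_{t_i}^t\de<c$ and $E-E^\zeta<E_2$. Theorem \ref{thm:3}\,(ii) applies on this interval. Since $\Xi$ is finite, $\dist(E(t),\Xi)\ge E(t)-E_\infty$ for large $t$. Hence
\[
\int_{t_i}^T\de\,dt\lesssim\int_0^{E(t_i)-E_\infty}\frac{d\eps}{\varphi(\eps)}\longrightarrow0\qquad\text{as }i\to\infty .
\]
By \eqref{eq:locen}, also $E-E^\zeta\le E_1+o(1)$ on $[t_i,T)$. So $T=\infty$ for large $i$, and the solution has finite length.

The convergence of $g(t)$ now follows from \cite{RT4}. The maps $u(t)$ converge to some $u_\infty$ in $L^2_{loc}(\Omega)$, and hence weakly in $H^1_{loc}(\Omega)$. Choose times along which $\de\to0$. By $\eps$-regularity \cite{DT}, along a subsequence the convergence is strong away from a finite set $S$ at which bubbles form. The limit is harmonic, and it is weakly conformal by \eqref{eq:L1} below. It extends across the punctures by \cite{SU}, and on each component it is constant or a branched minimal immersion by \cite{GOR}.

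Finally, \eqref{eq:locen} shows that $E^\zeta(t)$ has a limit for each $\zeta\in C_c^\infty(\Omega\setminus S)$, and the subsequence identifies this limit as $E^\zeta(u_\infty,g_\infty)$. So the convergence is strong on $\Omega\setminus S$ as $t\to\infty$. This proves Theorem \ref{thm:2}. Theorem \ref{thm:1} follows, since (a) is impossible when $\Es=\infty$.
\end{proof}

\section{Almost minimal maps on long cylinders}\label{sec:cut}

In this section we prove Lemma \ref{lem:cut}. We begin with a version of the standard angular energy estimate, compare \cite{To,HRT,RS}. Let $Z(s)$ be the part of $Z_\la$ within distance $1$ of $\{s\}\times S^1$.

\begin{lemma}\label{lem:ang}
Let $u\in H^2(Z_\la,N)$, $\la\ge4$, satisfy $\norm{wf}_{L^2}\le\de$ and $\norm{\na u}_{H^1(Z(s))}\le\eps$ for all $s$, where $\eps$ is sufficiently small. Put $c_0=|\bar u'(\la/2)|$. Then there is a function $b\ge0$ with $\sup w^{1/2}b+\norm b_{L^2}\lesssim\de$ such that
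\begin{gather*}
\norm{u^\perp}_{H^2(Z(s))}\lesssim b+\eps e^{-w/2},\qquad\norm{\na u}_{H^1(Z(s))}\lesssim c_0+b+\eps e^{-w/2},\\
c_0^2\lesssim|\Pi(\la/2)|+\de^2/\la+\eps^2e^{-\la/2}.
\end{gather*}
The constants depend only on $N$.
\end{lemma}

\begin{proof}
Let $\Theta(s)=\norm{u^\perp}_{H^2(Z(s))}$. Since $Q(\bar u)$ is independent of $\theta$, we have $\norm{\Delta u^\perp}_{L^2(Z(s))}\lesssim\eps\Theta(s)+\norm f_{L^2(Z(s))}$. Fourier expansion and local elliptic estimates give
\[
\Theta(s)\lesssim\eps e^{-w(s)}+\int e^{-|s-\si|}\norm{\Delta u^\perp}_{L^2(Z(\si))}\,d\si .
\]
For small $\eps$, iteration yields $\Theta\lesssim\eps e^{-w/2}+F$, where $F(s)=\int e^{-|s-\si|/2}\norm f_{L^2(Z(\si))}d\si$. Note that $\sup wF+\norm{wF}_{L^2}\lesssim\de$.

The mean satisfies $\bar u''+\Gamma(\bar u)(\bar u',\bar u')=\bar f+O(\eps\Theta)$, so the derivative of $|\bar u'|_{G(\bar u)}$ is $O(|\bar f|+\eps\Theta)$. The first two estimates follow with $b(s)=F(s)+|\int_s^{\la/2}F|$. The bounds on $b$ follow from the Cauchy--Schwarz and Hardy inequalities. The last estimate holds because $\Pi=|\bar u'|_G^2+O(\Theta|\bar u'|+\Theta^2)$.
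\end{proof}

Now fix an almost minimal sequence. A short closed geodesic of length $\ell$ has a collar $(-X,X)\times S^1$ with $X=\pi^2/\ell+O(1)$, on which $g=\rho^2(ds^2+d\theta^2)$. Both $\rho$ and $\inj_g$ are comparable to $1/w$, where now $w=1+X-|s|$. Moreover $f=\rho^2\tau_g(u)$, and $\norm{dz^2}_{L^2}$ is comparable to $X^{3/2}$, where $z=s+i\theta$.

We use two estimates of Rupflin and Topping for quadratic differentials $\Psi$, with constants that depend only on the genus. The first is $\norm{\Psi-P_g\Psi}_{L^1}\lesssim\norm{\bar\partial\Psi}_{L^1}$, from \cite{RT2}. The second is that $|\Rea\langle\Psi,dz^2\rangle_{L^2(\text{collar})}|\lesssim\norm\Psi_{L^1}$ whenever $P_g\Psi=0$. This is a special case of the formula for the derivative of $\ell$ in \cite[Lemma 2.2]{RT3}. Since $|\bar\partial\Phi|\lesssim|\tau||du|$, these estimates give
\begin{equation}\label{eq:L1}
\norm\Phi_{L^1}\lesssim\de,\qquad\Big|\int_{-X}^X\Pi\,\rho^{-2}\,ds\Big|\lesssim\de X^{3/2}.
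\end{equation}

\begin{lemma}\label{lem:hopf}
On each collar with $\ell\to0$ we have $|\Pi|\lesssim\de w^{-3/2}+\de^2w^{-1}$ wherever $w$ exceeds a fixed constant.
\end{lemma}

\begin{proof}
In case (i) of Theorem \ref{thm:3} we have $\norm{w^{3/2}f}_{L^2}\lesssim\de$, so $|\Pi(s)-\Pi(0)|\lesssim\de w(s)^{-3/2}$. Averaging with the weight $\rho^{-2}$ and using \eqref{eq:L1} gives $|\Pi(0)|\lesssim\de X^{-3/2}$, and the claim follows.

In case (ii), the energy on unit pieces of the collar is small outside two ends of bounded length. Otherwise translation and rescaling would produce a nonconstant harmonic sphere from the set $\{\inj_g<r\}$, contradicting $E_1<\Es$. By $\eps$-regularity, Lemma \ref{lem:ang} applies outside these ends, and gives
\[
|\Pi(s)-\Pi(0)|\lesssim\de\big(c_0w^{-1/2}+\de w^{-1}+e^{-w/2}\big).
\]
The ends contribute $O(\de)$ to the integral in \eqref{eq:L1}. Averaging as before, we find $|\Pi(0)|\lesssim\de X^{-3/2}+\de c_0X^{-1/2}+\de^2X^{-1}$. The last estimate of Lemma \ref{lem:ang} then yields $c_0\lesssim\de^{1/2}X^{-3/4}+\de X^{-1/2}+e^{-X/2}$. Inserting this into the two previous bounds proves the claim.
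\end{proof}

\begin{lemma}\label{lem:dec}
There is a countable list of models without springs such that the following holds for each small $\eps>0$. After passing to a subsequence, the surfaces $(M,g_i)$ are conformal to $(\Sigma(\la_i),g_{\si_i})$ for one of these models, with $\si_i\to\si_\infty$ and $\la_{i,j}\to\infty$. On $\Sigma$, extended by any fixed length into the necks, $u_i$ converges in $H^2$ and has tension $O(\de_i)$ in $L^2$. On each neck,
\begin{equation}\label{eq:neck}
\norm{\na u}_{H^1(Z(s))}\le\eps,\qquad\norm{wf}_{L^2}\lesssim\de,\qquad|\Pi(\la/2)|\lesssim\de\la^{-3/2}+\de^2\la^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We use plumbing coordinates on the Deligne--Mumford spaces of pointed surfaces \cite{Wo,HK}. Every smooth surface near a given stable nodal surface is obtained from it in two steps. One deforms the complex structure away from the nodes by a Beltrami coefficient from a fixed finite-dimensional space. Then one replaces each node by a long cylinder, glued in with a twist. We regard the twist as a further deformation of the metric on a fixed annulus. Covering each stratum by countably many such charts, and allowing $\Sigma$ to extend any integer distance into the necks, gives the list of models.

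By the Schwarz lemma, the conformal factor of $g_i$ is bounded on $\Sigma$ and is $O(1/w)$ on the necks. This gives the bounds on the tension.

The marked points are chosen by the usual bubbling argument, compare \cite{DT,Pa,CT}. Start with none, and pass to a subsequence along which the pointed surfaces converge and $u_i$ converges weakly on each component. Suppose that energy concentrates at a point of a component, or that some unit pieces far from both ends of a neck carry a definite amount of energy. After rescaling and translation we then obtain a nonconstant harmonic map on $\C$ or $\C\setminus\{0\}$. We mark three fixed points in the rescaled coordinate. The new limit surface contains all previous components and a new one that carries this harmonic sphere. Each step accounts for energy at least $\Es$, so the process stops. At that stage $\eps$-regularity gives the $H^2$-convergence, and it gives the first bound in \eqref{eq:neck} once $\Sigma$ extends far enough into the necks.

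It remains to bound $\Pi$. If the neck is null-homotopic, then one of its boundary circles bounds a disc that contains it. Let $\zeta$ map this disc conformally onto the unit disc, with its zero beyond the neck. Otherwise the neck is homotopic to a geodesic of length $O(1/\la)$. We then lift it to the corresponding annular cover and let $\zeta$ be the exponential of the collar coordinate. In both cases $\zeta$ is injective and nonzero on the neck. By Koebe's theorem $\zeta'/\zeta$ is bounded there. Its mean is $\pm1$, so $\zeta'/\zeta=\pm1+O(e^{-w})$.

Let $\Pi^*$ be the quantity $\Pi$ computed in the coordinate $\log\zeta$, on a circle $|\zeta|=\text{const}$ that meets $\{s=\la/2\}$. In the second case Lemma \ref{lem:hopf} gives $|\Pi^*|\lesssim\de\la^{-3/2}+\de^2\la^{-1}$. In the first case the circle has radius $O(e^{-\la/2})$, and Stokes' theorem on the enclosed disc gives $|\Pi^*|\lesssim\de e^{-\la/2}$. We compare the two coordinates by Stokes' theorem, average over $s\in[\la/2,\la/2+1]$, and use Lemma \ref{lem:ang}:
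\begin{align*}
|\Pi(\tfrac\la2)-\Pi^*|&\lesssim e^{-\la/2}\norm\Phi_{L^1}+\int_{|s-\la/2|\le2}|f||\na u|\\
&\lesssim\de e^{-\la/4}+\de\la^{-1}\big(|\Pi(\tfrac\la2)|^{1/2}+\de\la^{-1/2}\big).
\end{align*}
Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
We apply Lemma \ref{lem:dec} with a number $\eps'$ much smaller than $\eps$. By Lemma \ref{lem:ang}, on each neck
\begin{equation}\label{eq:decay}
c_0^2\lesssim\de\la^{-3/2}+\de^2\la^{-1}+e^{-\la/2},\qquad\norm{\na u}_{H^1(Z(s))}\le C\de^{1/2}+C_0\eps'e^{-w/2},
\end{equation}
where $C_0$ depends only on $N$. Let $\La=4|\log\de|$. We call a neck \emph{long} if $\la>4\La$ and \emph{short} otherwise. After passing to a subsequence, the type of each neck is independent of $i$.

\emph{Step 1: the middle of a long neck.} Let $J=[\La,\la-\La]$, and set $\mu=|J|^{-1/2}$, $b^-=\bar u(\La)$ and $b^+=\bar u(\la-\La)$. Lemma \ref{lem:ang} and \eqref{eq:decay} give
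\begin{equation}\label{eq:mid}
\int_{J\times S^1}|\na u|^2\lesssim\de\mu+\de^2,\qquad\norm{u^\perp}_{H^2(J\times S^1)}\lesssim\de .
\end{equation}
Since $1/w$ is bounded in $L^2$, we have $\int_J|\bar u''|\lesssim\int_{J\times S^1}|\na u|^2+|f|\lesssim\de$. The average of $\bar u'$ over $J$ is $\mu^2(b^+-b^-)$, so
\begin{equation}\label{eq:force}
\bar u'=\mu^2(b^+-b^-)+O(\de)\qquad\text{on }J .
\end{equation}
By \eqref{eq:mid} and the Cauchy--Schwarz inequality, $\mu|b^+-b^-|^2\lesssim\de+\de^2/\mu$. As $N$ is bounded, also $\mu|b^+-b^-|^2\lesssim\mu$. Using the first bound if $\mu\ge\de$ and the second otherwise, we get $\mu|b^+-b^-|^2\lesssim\de$.

We claim that
\begin{equation}\label{eq:spring}
E(u;J\times S^1)=\pi\mu^2|b^+-b^-|_{G(b^-)}^2+O(\de^{4/3}).
\end{equation}
If $\mu\le\de^{1/3}$, both sides are $O(\de^{4/3})$ by \eqref{eq:mid}. Otherwise $|J|\le\de^{-2/3}$, and \eqref{eq:mid} shows that the oscillation of $u$ on $J\times S^1$ is $O(\de^{1/3})$. Replacing $G(u)$ by $G(b^-)$ then changes the energy by $O(\de^{4/3})$. For the constant metric $G(b^-)$, the energy exceeds the spring term by $O(\de^2|J|)$, by \eqref{eq:mid} and \eqref{eq:force}. This proves \eqref{eq:spring}.

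We discard $J\times S^1$ and declare the two new boundary circles a spring pair.

\emph{Step 2: harmonic replacement.} What remains of the necks are the short necks and the two end pieces of each long neck. Let $Z_L$ be one of these cylinders, with its own weight $w$. Then $L\to\infty$ and $L\le4\La$, so $\de^{1/2}\le e^{-L/32}$. By \eqref{eq:decay},
\[
\norm{\na u}_{H^1(Z(s))}\le2C_0\eps'e^{-w/20},\qquad\bar u'(L/2)=o(e^{-L/40}).
\]
Moreover $|\Pi(L/2)|\lesssim\de L^{-3/2}$. For a short neck this follows from \eqref{eq:neck}. For an end piece it follows from the bound $|\Pi(\La/2)|\lesssim c_0^2+\de^2+e^{-\La/2}$ given by Lemma \ref{lem:ang}.

On an end piece we first subtract a cut-off of $u^\perp$ near the spring circle, so that the map equals $b^\pm$ there. This correction is $O(\de)$ in $H^2$ and changes the energy by $O(\de^{3/2})$. Next we solve
\[
\Delta z=Q(u+z)-Q(u)-f,\qquad z|_{\partial Z_L}=0 .
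\]
For functions that vanish on $\partial Z_L$, Hardy's inequality and elliptic estimates give
\[
\norm{z/w}_{L^2}+\norm{\na z}_{H^1}+\sup w^{-1/2}|z|\lesssim\norm{w\Delta z}_{L^2},
\]
uniformly in $L$. In the norm $\norm{w\Delta z}_{L^2}$, the equation is therefore a contraction on a ball of radius $C\de$, with Lipschitz constant $O(\eps'+\de L^2)$. The map $u+z$ is harmonic. We cut off $z$ within distance $1$ of each end that is attached to $\Sigma$, and call the result $v$.

Up to constant factors, $v$ satisfies the same decay bounds as $u$, and its tension is $O(\de)$. Passing from $u$ to $v$ changes the energy by a further $O(\de^2)$, and it changes the mean normal derivative on a spring circle by $O(\de)$. It changes $\Pi(L/2)$ by $O(\de^{3/2}+\de e^{-L/4})=O(\de L^{-3/2})$.

Finally we shorten each cylinder by $3$ at both ends and enlarge $\Sigma$ accordingly. At each spring circle this adds to $\Sigma$ a cylinder of fixed length, on which $v_i$ subconverges in $H^2$ to a constant. The models that arise in this way form a countable list. Interior estimates give \eqref{eq:small}, and the remaining claims have been proved above.
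\end{proof}

\section{Expansion of harmonic necks}\label{sec:exp}

In this section we prove Lemma \ref{lem:exp}. We solve the equation for complex $\la$, solve it again in a Banach algebra of formal series, and compare the two solutions. Throughout, $T=e^{-\la/40}$.

\emph{Step 1: the exact solution.} Let $|\arg\la|<\pi/4$ and let $|\la|$ be large. We let $s$ run along the polygon with vertices $0,1,\la-1,\la$. The solution of $\Delta U=0$ with data $\xi$ is
\[
U^0_\xi=m+Tc\,(s-\tfrac\la2)+e^{-s|\partial_\theta|}\psi_-+e^{-(\la-s)|\partial_\theta|}\psi_+ .
\]
The solution $\cK f$ of $\Delta U=f$ with zero data has the Fourier coefficients
\[
(\cK f)_0=\int_{\la/2}^s(s-\si)f_0\,d\si,\qquad(\cK f)_k=-\frac1{2|k|}\Big(\int_0^se^{-|k|(s-\si)}f_k\,d\si+\int_s^\la e^{-|k|(\si-s)}f_k\,d\si\Big).
\]
Set $\omega=\exp(-\frac1{20}\min(\Rea s,\Rea(\la-s)))$, so that $\omega\ge|T|$, and let
\[
\norm V_*=\sup_s\,\omega^{-1}\big(\norm V_{A^{3/2}}+\norm{V_s}_{A^{1/2}}\big).
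\]
Uniformly in $\la$, we have $\norm{U_\xi^0-m}_*\lesssim\eps_0$ and $\norm{\cK f}_*\lesssim\sup\omega^{-1}\norm f_{A^{1/2}}$. The space $A^{1/2}$ is an algebra, and $Q$ is analytic and quadratic in the gradient. Hence
\begin{equation}\label{eq:fix}
U=U_\xi^0+\cK Q(U)
\end{equation}
is a contraction on a ball $\norm{U-m}_*\le\eps_1$, if $\eps_1$ is small and $\eps_0\ll\eps_1$. If we parametrise each edge of the polygon affinely, the iterates are holomorphic in $(\xi,\la)$, and so is the solution. A harmonic map that satisfies \eqref{eq:small} lies in this ball and solves \eqref{eq:fix} with its own data. This proves every claim except the expansion.

\emph{Step 2: formal series.} Let $z=s+i\theta$, $S=Ts$ and $L=T\la$. For $\al\in\Z$ put
\[
Z_\al=e^{-\al z}\ \text{ if }\al\ge0,\qquad Z_\al=e^{\al(\la-z)}\ \text{ if }\al<0,
\]
and define $\bar Z_\be$ in the same way, with $s-i\theta$ in place of $z$. Set $Z'_\al=Z_\al$ for $\al\ne0$ and $Z_0'=T$, and define $\bar Z'_\be$ likewise. Since $Z_1Z_{-1}=T^{40}$,
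\begin{equation}\label{eq:prod}
Z_\al Z_{\al'}=T^{j}Z_{\al+\al'},\qquad Z_\al Z'_{\al'}=T^{j'}Z'_{\al+\al'}\qquad\text{for some integers }j,j'\ge0 .
\end{equation}
Fix an integer $K\ge2$, and regard $S,L,T$ as indeterminates. We consider formal series with the norm
\[
\Big\Vert\sum c_{\al\be abj}Z_\al\bar Z_\be S^aL^bT^j\Big\Vert=\sum|c_{\al\be abj}|\,(1+|\al-\be|)^{1/2}K^{-j}.
\]
They form a Banach algebra $\mathfrak W$. Let $\mathfrak W_{10}$, $\mathfrak W_{01}$ and $\mathfrak W_{11}$ be defined by the same formula, with $Z_\al\bar Z_\be$ replaced by $Z'_\al\bar Z_\be$, $Z_\al\bar Z'_\be$ and $Z'_\al\bar Z'_\be$ respectively. By \eqref{eq:prod}, multiplication $\mathfrak W\times\mathfrak W_{10}\times\mathfrak W_{01}\to\mathfrak W_{11}$ has norm at most $1$. The \emph{degree} of a monomial is its total degree in $S,L,T$, where $Z_0'$ and $\bar Z_0'$ each count as $T$.

On $Z_\al\bar Z_\be\,p(S,L,T)$, the operators $\partial_z$ and $\partial_{\bar z}$ act as $-\al+\frac T2\partial_S$ and $-\be+\frac T2\partial_S$. Let $\mathfrak U$ be the space of series $V$ that involve only powers $S^a$ with $a<K$, with the norm
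\[
\norm V_{\mathfrak W}+\norm{\partial_zV}_{\mathfrak W_{10}}+\norm{\partial_{\bar z}V}_{\mathfrak W_{01}} .
\]
Then $U^0_\xi-m$ has norm $O(\eps_0)$ in $\mathfrak U$. The structure of the equation enters through the identity
\[
Q(U)=-4\Gamma(U)(\partial_zU,\partial_{\bar z}U).
\]
It shows that $V\mapsto Q(m+V)$ is a holomorphic map from a ball in $\mathfrak U$ to $\mathfrak W_{11}$ that vanishes to second order at $0$. The ball and the bounds are independent of $K$.

We claim that $\cK$ maps the elements of $\mathfrak W_{11}$ of degree less than $K$ into $\mathfrak U$, with norm bounded independently of $K$, and that it does not lower degrees. On polynomials of degree less than $K$ in $S$, the operator $\frac T2\partial_S$ has norm at most $\frac12$. So for $\al\ne0$ the operator $I_\al=(-\al+\frac T2\partial_S)^{-1}$ has norm at most $2/|\al|$. Put $I_0p=2\int_0^Sp\,dS$. For every $\al$ we then have $\partial_z(Z_\al I_\al p)=Z'_\al p$. Hence
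\[
V=\tfrac14Z_\al\bar Z_\be I_\al I_\be p\qquad\text{solves}\qquad\Delta V=Z'_\al\bar Z'_\be p .
\]
We have $\norm V_{\mathfrak U}\lesssim\norm{Z'_\al\bar Z'_\be p}_{\mathfrak W_{11}}$, where for $\be=0\neq\al$ we use that $\partial_S$ commutes with $I_\al$. Each use of $I_0$ trades a factor $T$ for a factor $S$, so no power $S^K$ appears.

The data \eqref{eq:data} of $V$ are found by setting $S=0$, $L/2$ or $L$. They are series in $L$ and $T$ of norm $O(\norm V_{\mathfrak U})$. For the component $c$ this uses that $Z'_\al\bar Z_\al$ and $Z_\al\bar Z'_\al$ are divisible by $T$ at $s=\la/2$. The harmonic function with these data therefore has norm $O(\norm V_{\mathfrak U})$ in $\mathfrak U$. The degree lost in $c$ is restored by the factor $T(s-\la/2)=S-L/2$. Subtracting this harmonic function from $V$ proves the claim.

Let $[\,\cdot\,]_K$ denote the part of degree less than $K$. For small $\eps_0$, independent of $K$, the contraction principle gives a solution of
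\[
V_K=U^0_\xi-m+\cK[Q(m+V_K)]_K
\]
with $\norm{V_K}_{\mathfrak U}\lesssim\eps_0$. It is holomorphic in $\xi$. None of the operations lowers degrees, so induction on the iterates shows that $[V_{K'}]_K=[V_K]_K$ for $K'\ge K$.

\emph{Step 3: comparison.} Let $\vartheta=|T|\max(K,|\la|)$, and suppose first that $\vartheta\le1$. Then all our series can be evaluated on the polygon, and a series of norm $1$ whose terms have degree at least $j$ is $O(\vartheta^j)$ in $A^{1/2}$. Since $|Z_\al'|\le\omega$ and $V_K$ has mean zero at $s=\la/2$, we have $\norm{V_K}_*\lesssim\eps_0$. Moreover $m+V_K$ solves \eqref{eq:fix} up to $\cK$ applied to terms of degree at least $K$. Hence
\[
\norm{U-m-V_K}_*\lesssim|T|^{-1}\vartheta^K .
\]

The Cauchy data of $m+V_K$ at $s=1$ and $s=\la-1$ are obtained by setting $S=T$ and $S=L-T$. They are series in $L$ and $T$ of bounded norm. For $j<K$, their part of degree $j$ is $P_j(\la)T^j$, where $P_j$ is an $\cH$-valued polynomial of degree at most $j$ that does not depend on $K$. This part is $O(\vartheta^j)$ for every $\la$.

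So the Cauchy data of $U$ differ from $\sum_{j<K}P_j(\la)T^j$ by $O(K|T|^{-1}\vartheta^K)$. If $\vartheta>1$ the same bound holds, because the Cauchy data are bounded. Using this bound with $K+1$ in place of $K$ gives \eqref{eq:dulac} in the variable $\la/40$, with $H_0=P_0$. \qed

\section{A finiteness theorem for Dulac functions}\label{sec:fin}

In this section we prove Theorem \ref{thm:fin} and Corollary \ref{cor:KL}. The notation is independent of Sections \ref{sec:cut} and \ref{sec:exp}.

To avoid repeated passage to subsequences, we fix a nonprincipal ultrafilter on $\mathbb N$. Let $\sR$ be the real closed field of real sequences modulo equality for almost all $i$. Functions, sets and paths are applied to sequences term by term. Given an infinite $\La>0$, we call $x\in\sR$ \emph{$\La$-moderate} if $|x|\le\La^k$ for some $k\in\mathbb N$, and \emph{$\La$-negligible} if $|x|\le\La^{-k}$ for all $k\in\mathbb N$.

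Let $D_\eps=\{(a,\la)\in\C^d\times\C^m:|a_i|<\eps,\ |\arg\la_j|<\eps,\ |\la_j|>1/\eps\}$. Let $\cA_m$ be the ring of functions which, on some $D_\eps$, have the form
\[
F\big(a,h_1(A_1\la),\dots,h_l(A_l\la)\big).
\]
Here $F$ is real-analytic near the origin, the $h_i$ are Dulac functions, and the $A_i$ are nonzero linear forms with nonnegative rational coefficients. The ring $\cR=\cA_m[\la,x]$, with further variables $x=(x_1,\dots,x_q)$, is closed under differentiation.

We call $p=(a,\la,x)\in\sR^{d+m+q}$ a \emph{point of rank $m$} if $a$ is infinitesimal and the $\la_j$ are positive, infinite and \emph{independent}. Independence means that every nonzero rational combination $\sum c_j\la_j$ is comparable in size to $\max\{\la_j:c_j\ne0\}$.

An analytic curve $s\mapsto(a,\la,x)(s)$, $s\ge s_0$, is \emph{tame} if $\la_j(s)\ge e^{cs}$ for some $c>0$ and large $s$, and if the following holds. Let $I$ be any set of indices $i$ for which $x_i$ has no zero on the curve, and put
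\[
L_I(s)=s+\sum_j\log\la_j(s)+\sum_{i\in I}\big|\log|x_i(s)|\big| .
\]
Then there is $C$ such that, for large $s$, the curve extends holomorphically to the disc $|z-s|\le L_I(s)^{-C}$. Moreover, uniformly on these discs as $s\to\infty$,
\begin{equation}\label{eq:tame}
\begin{gathered}
a(z)-a(s)\to0,\qquad\la_j(z)/\la_j(s)\to1,\qquad x_i(z)/x_i(s)\to1\ \text{ for }i\in I,\\
|x_i(z)|\le2|x_i(s)|\,e^{\la_1(s)+\dots+\la_m(s)}\ \text{ for all }i .
\end{gathered}
\end{equation}

\begin{prop}\label{prop:ind}
Let $p=(p_i)$ be a point of rank $m$.
\begin{itemize}
\item[(a)] There are $f_1,\dots,f_r\in\cR$ that vanish at $p$ and have independent differentials there, with the following property. If $g\in\cR$ and $g(p)=0$, then for almost all $i$ the function $g$ vanishes on $\{f_1=\dots=f_r=0\}$ near $p_i$.
\item[(b)] Suppose that the numbers $e^{\la_j}$ and $x_j$ are $\La$-mo\-de\-rate. Then there is $p^*$ such that $p-p^*$ is $\La$-negligible and no element of $\cR$ has a nonzero $\La$-negligible value at $p^*$.
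\item[(c)] Let $X\ni p$ be a set of real points of $D_\eps\times\C^q$ that is defined by prescribing the signs $(+,0,-)$ of finitely many elements of $\cR$. Then almost all $p_i$ lie in one component of $X$, and this component contains a tame curve. If $m=0$, we can also arrange that $|x_j(s)|\ge e^{cs}$ whenever $x_j$ is infinite at $p$.
\end{itemize}
\end{prop}

We prove this by induction on $m$ in the next three subsections.

\subsection{Weierstrass systems}

Let $\oo$ be the maximal ideal of a proper convex subring of $\sR$ that contains $\R$. By a \emph{Weierstrass system} we mean $\R$-algebras $W_0\subset W_1\subset\cdots$ of functions on $\oo^n$, each given term by term by analytic functions on a box that contains $\oo^n$, with the following properties.
\begin{itemize}
\item[(W1)] $W_0$ is a real closed subfield of $\sR$. The ring $W_n$ contains the coordinates $y_1,\dots,y_n$ and is closed under differentiation and real linear substitutions. Each element of $W_n$ is bounded by an element of $W_0$.
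\item[(W2)] Call a monic $P\in W_{n-1}[y_n]$ a Weierstrass polynomial if its other coefficients take values in $\oo$. For such $P$ we have $W_n=PW_n+W_{n-1}[y_n]$. After a linear substitution, each of finitely many given nonzero elements of $W_n$ is a unit times a Weierstrass polynomial.
\end{itemize}

\begin{lemma}\label{lem:W}
Let $(y,x)\in\oo^n\times\sR^q$.
\begin{itemize}
\item[(a)] $W_n[x]$ is Noetherian.
\item[(b)] Suppose that $W_0$ and $x$ are $\La$-moderate and that $\oo$ contains the $\La$-negligible numbers. Then there is $(y^*,x^*)$, at negligible distance from $(y,x)$, at which no element of $W_n[x]$ has a nonzero negligible value.
\item[(c)] Suppose that $W_0\cap\oo\ne0$, and let finitely many elements of $W_n[x]$ be given. Then $(y,x)$ can be joined to a point with coordinates in $W_0$ by a path in $\oo^n\times\sR^q$ along which their signs are constant.
\end{itemize}
\end{lemma}

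\begin{proof}
Part (a) follows by induction from (W2) and Hilbert's basis theorem.

For (b), suppose first that $y^*$ has been found for $W_n$. The values at $y^*$ generate a subfield of the ring of moderate numbers. Since $\sR$ is real closed, a maximal subfield containing it maps onto the residue field of that ring. So we can choose $x^*$ in this maximal subfield.

It remains to find $y^*$, which we do by induction on $n$. If no nonzero element of $W_n$ is negligible at $y$, take $y^*=y$. Otherwise, after a linear substitution, some Weierstrass polynomial $P$ is negligible at $y$. Choose $y^*$ for the ring $W_{n-1}[y_n]$. Derivatives are moderate, so $P(y^*)$ is negligible and therefore zero. By division, $W_n$ and $W_{n-1}[y_n]$ take the same values at $y^*$.

For (c) we use induction on the number of variables. If $q=0$, we first use (W2) to replace the functions by Weierstrass polynomials; units have constant sign. In either case we then have finitely many polynomials in the last variable, and we add this variable to the list. We apply cylindrical decomposition \cite[Theorem 2.3.1]{BCR}. It gives finitely many integer polynomials in the coefficients with the following property: as long as their signs are fixed, the real roots depend continuously on the coefficients, and the position of the last variable relative to the roots determines all the original signs.

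We first move the last variable, within its cell, to a root, to the midpoint of two consecutive roots, or to an extreme root plus or minus a fixed positive element of $W_0\cap\oo$. We then move the other variables by the induction hypothesis, keeping the last variable in this position. The endpoint has coordinates in $W_0$, since $W_0$ is real closed. Roots of Weierstrass polynomials lie in $\oo$, so $y$ stays in $\oo^n$.
\end{proof}

Suppose now that the germs at $p$ of all elements of $\cR$ lie in a Noetherian ring of analytic germs. Then Proposition \ref{prop:ind}\,(a) follows. Choose $f_1,\dots,f_r\in\cR$ vanishing at $p$, with independent differentials and with $r$ maximal. By Cramer's rule there are vector fields $Y_k$ with coefficients in $\cR$ that span the tangent spaces of $\{f=0\}$ near $p$. By maximality, $g(p)=0$ implies $Y_kg(p)=0$. Finitely many of the iterated derivatives $Y_{k_1}\cdots Y_{k_l}g$, $l\ge0$, generate the ideal of all of them. They satisfy a linear system of differential equations along $\{f=0\}$ and vanish at $p$. So they vanish on $\{f=0\}$ near $p$.

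For $m=0$, the convergent power series form a Weierstrass system, which gives (a) and (b). Part (c) is classical \cite{BM}. Near $\{0\}\times(\R P^1)^q$ the set $X$ is semianalytic, so it has finitely many components there, and the curve selection lemma applies to each of them. A curve whose coordinates are meromorphic in $e^{-s}$ is tame.

\subsection{Charts and a vanishing lemma}

Let $m\ge1$, and assume Proposition \ref{prop:ind} for all smaller ranks. Let $\la_m$ be the largest of the $\la_j$ at $p$, let $\kappa_j\in[0,1]$ be the real number infinitely close to $\la_j/\la_m$, and let $J=\{j:\kappa_j>0\}$. By independence, the linear map
\[
\Q^J\to\R,\qquad\nu\mapsto\langle\nu\rangle=\sum_j\kappa_j\nu_j,
\]
is injective. We regard $b=(a,\la)$ as a point of rank $m-|J|$, by treating the $\la_j$ with $j\in J$ as $x$-variables. The corresponding ring is $\cB=\cA_{m-|J|}[\la]$. Set
\[
\La=\la_m\exp\sum_{j\notin J}\la_j,\qquad\ell=\Rea\la_m .
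\]
Let $\oo$ be the set of $\La(b)$-negligible numbers, and let $b^*$ be the point given by Proposition \ref{prop:ind}\,(b) for $b$ and $\La(b)$. Let $k$ be the real closure in $\sR$ of the field generated by the values of $\cB$ at $b^*$. All elements of $k$ are $\La(b)$-moderate.

Take a finite tuple $v^*$ of elements of $k$, and apply Proposition \ref{prop:ind}\,(a) to $(b^*,v^*)$. We append to $v^*$ the inverse of a nonzero Jacobian minor, and to the equations $f=0$ the equation that defines this inverse. Choose integers $n_i$ with $|v_i^*|<\La(b^*)^{n_i-3}$, and a small $\eps>0$. The conditions
\begin{equation}\label{eq:chart}
(a,\la)\in D_\eps,\qquad f(a,\la,v)=0,\qquad|\la_j/\la_m-\kappa_j|<\eps,\qquad|v_i|<|\La|^{n_i}
\end{equation}
define a complex manifold. By Proposition \ref{prop:ind}\,(c), applied to its real points, almost all terms of the sequence $(b^*,v^*)$ lie in one component $V$. We call $V$ a \emph{chart}. By the identity theorem,
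\begin{equation}\label{eq:ident}
\text{an element of }\cB[v]\text{ that is holomorphic over }D_\eps\text{ and vanishes at }(b^*,v^*)\text{ vanishes on }V.
\end{equation}

A chart \emph{refines} $V$ if it has more coordinates, the same $n_i$ for the old coordinates, and a smaller $\eps$. By \eqref{eq:ident} it then projects into $V$. Any two charts have a common refinement. Given $\eta>0$ and $\nu\in\Q^J$, on all sufficiently fine charts we have
\begin{equation}\label{eq:fine}
|\La|\le e^{\eta\ell},\qquad\big|\Rea(\nu\cdot\la)-\langle\nu\rangle\ell\big|\le\eta\ell .
\end{equation}

\begin{lemma}\label{lem:van}
Let $g$ be holomorphic on a chart $V$. If $|g|\le\exp(-e^{\eta\sqrt\ell})$ for some $\eta>0$ wherever $\ell$ is large, then $g=0$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:ind}\,(c) to the real points that satisfy \eqref{eq:chart} with $\eps/2$ and $n_i-3$ in place of $\eps$ and $n_i$. This gives a tame curve in $V$ along which $\ell\ge e^{cs}$. Let $I$ consist of the coordinates $\la_j$ with $j\in J$. Then $L_I\lesssim\log\ell$.

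By \eqref{eq:tame}, for large $s$ the holomorphic discs lie in $V$, and they satisfy the inequalities in \eqref{eq:chart} with room to spare. The first two derivatives of $f$ and the inverse of its Jacobian minor are $O(e^{C\ell})$. So around each point of these discs, $V$ contains a graph over a polydisc of radius $e^{-C\ell}$. Let $\phi$ be any partial derivative of $g$ in these graph coordinates, restricted to the discs. Cauchy's estimate gives $|\phi|\le\exp(-e^{\eta\sqrt{\ell(s)}/2})$ on the disc around $s$, for all $s\ge s_1$ and any sufficiently large $s_1$.

Let $s_2>s_1$ be such that $\ell\le\ell_2:=\ell(s_2)$ on $[s_1,s_2]$. Then $s_2\lesssim\log\ell_2$, and $\phi$ is holomorphic and bounded by $1$ within distance $(\log\ell_2)^{-C}$ of $[s_1,s_2]$. After at most $(\log\ell_2)^{C'}$ applications of the three circle theorem, we obtain
\[
|\phi(s_1)|\le\exp\big(-\gamma^{(\log\ell_2)^{C'}}e^{\eta\sqrt{\ell_2}/2}\big)
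\]
with a fixed $\gamma\in(0,1)$. Letting $\ell_2\to\infty$ shows that $\phi(s_1)=0$. So $\phi$ vanishes for all large $s$, and by analyticity it vanishes along the whole curve. Thus $g$ vanishes to infinite order at a point of the connected manifold $V$.
\end{proof}

\subsection{The induction step}

We now construct a Weierstrass system for the variables $y=b-b^*$. Fix a chart $V$, a number $\eta\in(0,\frac12)$, and radii $r_1,\dots,r_n$ that are negative powers of $|\La|$. For a power series in $y$ whose coefficients are functions on $V$, let $\norm{\sum c_\al y^\al}=\sum|c_\al|r^\al$. This norm is a function on $V$, and so is $K=e^{\eta\sqrt\ell}$.

An \emph{expanded function} is a power series $g$ in $y$, with coefficients that are holomorphic on $V$ and real at real points, together with a formal series $\sum_\nu g_\nu e^{-\nu\cdot\la}$, subject to the following conditions.
\begin{itemize}
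\item[(E1)] The exponents $\nu\in\Q^J$ satisfy $\langle\nu\rangle\ge0$, and only finitely many $\langle\nu\rangle$ lie below any given bound. Each $g_\nu$ is a power series in $y$ whose coefficients belong to $\cB[v]$ and are holomorphic over $D_\eps$.
\item[(E2)] Each $\norm{g_\nu}$ is bounded by a power of $|\La|$ on some refinement of $V$.
\item[(E3)] On $V$, the following quantity is bounded by a power of $|\La|$:
\[
\tn g=\sum_{\langle\nu\rangle<K}e^{\eta\langle\nu\rangle\ell}\,\norm{g_\nu e^{-\nu\cdot\la}}+e^{\eta K\ell}\,\Big\Vert g-\sum_{\langle\nu\rangle<K}g_\nu e^{-\nu\cdot\la}\Big\Vert .
\]
\end{itemize}
The norm $\tn\cdot$ is submultiplicative, and it decreases when we decrease $\eta$ or the radii. We allow these changes and the refinement of $V$, and let $W_n^+$ be the resulting ring of germs. Put $W_n=W_n^+[e^{\la_m}]$. After halving $\eta$ and refining $V$, we have
\begin{equation}\label{eq:pos}
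\tn{g-g_0}\le e^{-c\ell}\qquad\text{for some }c>0 .
\end{equation}

\begin{lemma}\label{lem:sys}
Evaluation at $(b^*,v^*)$ identifies the rings $W_n$ with a Weierstrass system. On a suitable chart, each nonzero element of $W_0$ has the form
\begin{equation}\label{eq:lead}
v_i\,e^{-\nu\cdot\la}\,(1+O(e^{-c\ell})),
\end{equation}
where $c>0$ and both $v_i$ and $1/v_i$ are coordinates. If $f\in\cA_m[\la]$, then $f(b^*+y)$ belongs to $W_n$ for $n=d+m$.
\end{lemma}

\begin{proof}
\emph{Leading terms.} Let $g\in W_n^+$. If every $g_\nu$ vanishes at $(b^*,v^*)$, then every $g_\nu$ vanishes on $V$ by \eqref{eq:ident}. By (E3) and Lemma \ref{lem:van}, all coefficients of $g$ then vanish, so $g=0$.

Otherwise let $\nu_0$ be the exponent with least $\langle\nu_0\rangle$ for which $g_{\nu_0}\ne0$. Then $e^{\nu_0\cdot\la}g\in W_n^+$. To verify (E3), we halve $\eta$. For the remainder and the terms with large $\langle\nu\rangle$, the smaller weights compensate for the factor $e^{\nu_0\cdot\la}$. The finitely many other terms are bounded by (E2) and \eqref{eq:fine}.

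Some coefficient of $g_{\nu_0}$ is a nonzero element of $k$ at the base point. So \eqref{eq:pos} shows that evaluation is injective, and it also gives \eqref{eq:lead}. If $g_0$ has a nonzero constant term, we add the inverse of this term to the coordinates and shrink the radii. Then $g$ can be inverted by a geometric series. In particular $W_0$ is a field.

\emph{Division.} Let $f\in W_n^+$ satisfy $f_0(0,\dots,0,y_n)=y_n^e+O(y_n^{e+1})$. After a linear substitution, each of finitely many nonzero elements of $W_n$ has this form up to a factor in $W_0$. We choose first $r_n$ and then the other radii to be sufficiently high powers of $1/|\La|$, so that $\norm{f_0-y_n^e}\le r_n^e/4$. By \eqref{eq:fine} and \eqref{eq:pos}, we can arrange that $\tn{f-y_n^e}\le r_n^e/2$.

Let $\mathsf Q$ be the operator that takes the quotient under division by $y_n^e$. Its norm is at most $r_n^{-e}$. For $g\in W_n^+$, the equation
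\[
q=\mathsf Qg-\mathsf Q\big((f-y_n^e)q\big)
\]
is therefore solved by a Neumann series that converges in $\tn\cdot$, and $g-qf$ is a polynomial in $y_n$ of degree less than $e$.

To verify (E1) for $q$, give $y_n$ weight $1$, the other variables weight $e+1$, and $e^{-\nu\cdot\la}$ a weight that is a large multiple of $\langle\nu\rangle$. Each step of the Neumann series raises the weight by at least $1$. So each coefficient of $q_\nu$ is a polynomial in finitely many coefficients of $f$ and $g$. Condition (E2) follows by induction on $\langle\nu\rangle$ from the same equation. Dividing $y_n^e$ by $f$ gives preparation in the usual way. This proves (W2).

The case $e=1$ shows that the valuation ring $W_0^+$ is Henselian. Its residue field $k$ is real closed and its value group $\Q^J$ is divisible, so $W_0$ is real closed. The rest of (W1) follows by shrinking the radii and using Cauchy's estimate.

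\emph{The ring $\cA_m$.} Let $A$ be one of the linear forms, and suppose that its coefficients $\nu\in\Q^J$ on $J$ are not all zero. We expand $h(A(\la+y))$ by \eqref{eq:dulac}. On a fine chart, and for $j\lesssim K$, both the $j$th term and the $j$th remainder have norm at most
\[
(Cj\ell)^{Cj}e^{-j\langle\nu\rangle\ell/2}\le e^{-j\langle\nu\rangle\ell/3}.
\]
So for $\eta<\frac13$ we have a Banach space valued expanded function of exponentially small norm. We insert these functions into the Taylor series of $F$ with respect to the corresponding arguments. The series converges in $\tn\cdot$. Each $g_\nu$ is a finite sum of elements of $\cB$, evaluated at $(a,\la)+y$, so (E1) and (E2) hold as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ind}]
Write $p=(b^*+y,x)$ with $y\in\oo^n$. Parts (a) and (b) follow from Lemmas \ref{lem:W} and \ref{lem:sys}.

For (c), Lemma \ref{lem:W}\,(c) joins $p$ within $X$ to a point $(b^*+y^0,x^0)$, where $y^0$ and $x^0$ have coordinates in $W_0$. On a fine chart these are holomorphic functions, and $y^0=O(e^{-c\ell})$. Consider the map
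\[
\Psi(a,\la,v)=\big((a,\la)+y^0,\ x^0\big).
\]
If $f$ is one of the functions that define $X$, then division by the polynomials $y_i-y_i^0$ shows that $f\circ\Psi\in W_0$. So $f\circ\Psi$ is zero or has the form \eqref{eq:lead}.

Let $X'$ be the set of real points that satisfy \eqref{eq:chart} with $\eps/2$ and $n_i-3$, and at which each $v_i$ has the sign of $v_i^*$. By induction, the component of $X'$ that contains $(b^*,v^*)$ contains a tame curve $\gamma'$. If the chart is fine enough, $\Psi$ maps this component into $X$. It remains to show that $\Psi\circ\gamma'$ is tame.

Write the nonzero coordinates $x_i^0$ as $v_ie^{-\nu_i\cdot\la}(1+O(e^{-c\ell}))$. Given $I$, we use the tameness of $\gamma'$ for the set $I'$ that consists of the $\la_j$ with $j\in J$ and the $v_i$ with $i\in I$. If $\nu_i=0$ for all $i\in I$, then $L_{I'}$ and $L_I$ are comparable, and the first line of \eqref{eq:tame} carries over.

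Otherwise $L_I\gtrsim\ell$ by \eqref{eq:fine}, and $L_{I'}\lesssim L_I$. We shrink the discs by a further factor $L_I^{-2}$. By the Schwarz lemma, $\la_j(z)-\la_j(s)\to0$ on the smaller discs, and the first line of \eqref{eq:tame} again follows. In both cases the second line holds because $\nu_i\cdot(\la(z)-\la(s))=o(\ell)$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:fin} and Corollary \ref{cor:KL}}

\begin{proof}[Proof of Theorem \ref{thm:fin}]
Otherwise there is a set defined by sign conditions and a sequence $(a,\la)$ of points in distinct components of it. We treat all bounded coordinates as $a$-variables, centred at their limits.

Let $\mathcal V$ be the $\Q$-span of the infinite $\la_j$, modulo finite numbers. We claim that $\mathcal V$ has a positive independent basis in which any given finite set of positive elements has nonnegative coordinates. Let $\mathcal V'$ be the subspace of elements that are infinitely smaller than the largest ones. Then $\mathcal V/\mathcal V'$ embeds in $\R$ as an ordered group. A finite subset of an open half-space lies in the interior of a rational simplicial cone whose generators lie in that half-space. So $\mathcal V/\mathcal V'$ has a positive basis in which the nonzero images of the given elements have positive coordinates. We lift this basis to $\mathcal V$, and subtract a large element of $\mathcal V'$ from each lift, so that the remainders of the given elements in $\mathcal V'$ become nonnegative. The claim follows by induction on the dimension.

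Thus $\la_j=A_j\tilde\la+c_j+a_j'$, where the $\tilde\la_l$ are independent, the $c_j$ are real, and the $a'_j$ are infinitesimal. The function $h_j(\,\cdot+c_j+a'_j)$ is a Dulac function with values in the bounded holomorphic functions of $a_j'$. In the variables $(a,a',\tilde\la)$, Proposition \ref{prop:ind}\,(c) therefore applies. It places almost all of our points in one component, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KL}]
We may assume that $F(0)=0$. In the coordinates $a$ and $x_j=\la_j^{-1/2}$, the function $\cE$ is $C^1$ on a small compact box $\{|a_i|\le r,\ 0\le x_j\le r\}$. The squared norm of its gradient is
\[
W=|\partial_a\cE|^2+4\sum_j\la_j^3|\partial_{\la_j}\cE|^2 .
\]
Theorem \ref{thm:fin} applies on each open face of the box, including the interior. On a face with $x_j=0$ we set $h_j=0$. An analytic function is constant on each component of its critical set. So there is $\eps_0>0$ such that the restrictions of $\cE$ to the faces have no critical points in $\{0<|\cE|<\eps_0\}$. We work in this set, where $W>0$.

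Let $l$ be a generic linear function of the $a_i$ and the $1/\la_j$. In each face, let $\mathcal P$ be the set where $d(We^l)\wedge d\cE=0$. By Sard's theorem, $\mathcal P$ is an analytic curve that is cut out transversally. The points at which $a_i$, $\la_j$, $\cE$ or $W$ has vanishing derivative along $\mathcal P$ are described by rank conditions. By Theorem \ref{thm:fin}, $\mathcal P$ is therefore a finite union of points and arcs on which each of these functions is constant or strictly monotone. In particular, the arcs have finite length in the coordinates $(a,x)$.

After decreasing $\eps_0$, we need only consider arcs along which $|\cE|$ decreases to zero. On such an arc we write $\sqrt W=\varphi_k(|\cE|)$. The function $\varphi_k$ is monotone, and $\int_0d\eps/\varphi_k(\eps)$ is at most the length of the arc. So near zero, $\varphi_k$ is bounded below by an admissible function.

The minimum of $We^l$ on a nonempty level set $\{|\cE|=\eps\}$ is attained on the curve $\mathcal P$ of some face. Since $l$ is bounded, it follows that $\sqrt W\gtrsim\min_k\varphi_k(|\cE|)$.
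\end{proof}

\appendix
\section{Bubbles in the thin part}\label{app}

We show that Theorem \ref{thm:3}\,(ii) fails for $N=S^2$ if the hypothesis on $E_r$ is omitted. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,\pi/3]$ and $\chi=1$ on $[2\pi/3,\pi]$. For small $\kappa>0$, let $h$ be the even solution of
\[
h'^2=\sin^2h-\kappa\chi(h)
\]
that tends to $0$ at $\pm\infty$ and has maximum $h_1=\pi-\arcsin\sqrt\kappa$. The map $u=(e^{i\theta}\sin h,\cos h)$ on $\R\times S^1$ has energy
\[
4\pi(1-\cos h_1)+2\pi\int_{-\infty}^0(\sin h-h')^2\,ds=8\pi-\pi\kappa+o(\kappa).
\]
Its tension is $O(\kappa)$ and is supported in two pieces of bounded length. Its Hopf differential is $-\kappa\chi(h)\,dz^2$.

We cut off $h$ where $h\le\kappa^2$, so that $u$ is constant outside a cylinder of length $O(|\log\kappa|)$. We place this cylinder at one end of a collar in $M$ and extend $u$ by a constant. Then $\norm{\tau_g(u)}_{L^2}\lesssim\kappa|\log\kappa|$. On the collar, $\Phi$ pairs only with the $dz^2$-component of a holomorphic differential, and $\norm{dz^2}_{L^2}\to\infty$ as the collar degenerates. So for a sufficiently long collar we also have $\norm{P_g\Phi}_{L^2}\le\kappa$.

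The inequality in (ii) would now force $8\pi\in\Xi$ and $\varphi(\kappa)\lesssim\kappa|\log\kappa|$. No admissible function satisfies this bound.

\end{document}
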